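\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\tn}{\otimes}
\newcommand{\bA}{{\bf A}}
\newcommand{\bC}{{\bf C}}
\newcommand{\bF}{{\bf F}}
\newcommand{\bN}{{\bf N}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bQ}{{\bf Q}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\Gm}{{\bf G}_{\mathrm m}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\zhat}{\hat{\bZ}}
\newcommand{\qbar}{\bar{\bQ}}
\newcommand{\zpos}{\bN'}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\sub}{\subseteq}

\newtheoremstyle{mythm}{}{}{\itshape}{}{\bfseries}{}{ }%
  {\thmnumber{#2.\hspace{1.5mm}}\thmname{#1}\thmnote{ #3}.}
\theoremstyle{mythm}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
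\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title{Toric uniformization and integral models of $\Lambda$-rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a reduced $\Lambda$-ring which is finitely generated over the
rational numbers has an integral model if and only if it has a finite extension
which is a product of certain monoid algebras, and we determine the maximal
model. In dimension zero this is a theorem of Borger and de~Smit. More
generally, we prove that every reduced separated $\Lambda$-scheme of finite type
whose components map onto $\Spec\bZ$ is covered by toric schemes over $\mu_r$,
as predicted by Borger. The connected normal ones are quotients of open
subschemes of toric schemes by finite groups.
\end{abstract}

\maketitle

\section*{Introduction}

By a theorem of Wilkerson~\cite{Wilkerson}, a $\Lambda$-structure on a
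torsion-free commutative ring $A$ amounts to a family of commuting endomorphisms
$\psi_p$, indexed by the primes, with $\psi_p(a)\equiv a^p \bmod pA$. The basic
examples are the algebras $\bZ[M]$ of commutative monoids $M$, where
$\psi_p(m)=m^p$ for $m\in M$. Borger and de~Smit~\cite{BdS} suggested that very
few finitely generated rings should carry such a structure, and they confirmed
this in dimension zero. Their main theorem says that a finite \'etale
$\Lambda$-ring over $\bQ$ has a model finite over $\bZ$ exactly when its set of
geometric points is a set with a continuous action of the multiplicative monoid
$\zhat^\circ$. Equivalently, it must embed in a power of
$\bQ[\mu_r]=\bQ[\bZ/r\bZ]$ for some $r$. The purpose of this paper is to remove
the restriction on the dimension.

By a \emph{$\Lambda$-scheme} we will mean a separated flat scheme $X$ of finite
type over $\bZ$ with commuting endomorphisms $\psi_p$ such that $\psi_p$ induces
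the Frobenius map on the fiber $X_p$. This says nothing at $p$ about an
irreducible component that misses $X_p$. So we call a scheme \emph{full} if each
of its irreducible components maps onto $\Spec\bZ$. An \emph{integral
$\Lambda$-model} of a $\Lambda$-ring $K$ over $\bQ$ is a sub-$\Lambda$-ring $A$,
finitely generated as a ring, such that $\bQ\tn A=K$ and $\Spec A$ is full.

\begin{thm}\label{thm-A}
Let $K$ be a reduced finitely generated $\bQ$-algebra with a
$\Lambda$-structure. Then $K$ has an integral $\Lambda$-model if and only if
there are finitely generated submonoids $M_1,\dots,M_n$ of a group
$\bZ/r\bZ\times\bZ^d$ and an inclusion of $\Lambda$-rings
\[
K\sub \bQ[M_1]\times\dots\times\bQ[M_n]
\]
under which the right side is a finite $K$-module. In this case,
$K\cap\prod_j\bZ[M_j]$ is an integral $\Lambda$-model, and it contains every
other.
\end{thm}

If $K$ has dimension zero, the $M_j$ are finite cyclic groups, and we recover
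the two theorems of~\cite{BdS}. In general we obtain:

\begin{cor}\label{cor-B}
Every reduced finitely generated $\Lambda$-ring with full spectrum is a
sub-$\Lambda$-ring of $\bZ[\mu_r][t_1^{\pm1},\dots,t_d^{\pm1}]^n$ for some $r$,
$d$ and $n$.
\end{cor}

We will deduce these from a theorem about schemes that need not be affine. Write
$\mu_r=\Spec\bZ[\bZ/r\bZ]$ and $T=\Gm^d$. A fan $\Sigma$ defines a toric scheme
$Y_\Sigma\supseteq T$ over $\bZ$, and the power maps make $\mu_r\times Y_\Sigma$
a $\Lambda$-scheme.

\begin{thm}\label{thm-C}
Let $X$ be a reduced full $\Lambda$-scheme with irreducible components
$X_1,\dots,X_n$. Then there are an integer $r\geq1$, smooth projective toric
schemes $Y_i\supseteq T_i$ with $\dim Y_i=\dim X_i$, open sub-$\Lambda$-schemes
\[
\mu_r\times T_i\sub U_i\sub\mu_r\times Y_i,
\]
and a proper surjective map of $\Lambda$-schemes $\coprod_i U_i\to X$. If $X$
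is proper, then $U_i=\mu_r\times Y_i$.
\end{thm}

If $X$ is not full, a similar statement holds once finitely many primes are
inverted; see~\ref{rmk-nonfull}. For normal schemes we have a classification.

\begin{thm}\label{thm-D}
Every connected normal full $\Lambda$-scheme $X$ is isomorphic to a quotient
$U/G$, where $G\sub\GL_d(\bZ)$ is a finite group preserving a fan $\Sigma$, and
$U$ is a $G$-stable open subscheme of $Y_\Sigma$ obtained by deleting the
closures of finitely many boundary orbits of closed fibers. If $X$ is proper or
affine, then $U=Y_\Sigma$. Conversely, any such quotient that exists as a scheme
is a connected normal full $\Lambda$-scheme.
\end{thm}

In particular, the finitely generated normal $\Lambda$-domains in which no prime
is invertible are the invariant rings $\bZ[\kappa^\vee\cap\bZ^d]^G$, where
$\kappa$ is a strictly convex rational polyhedral cone and $G\sub\GL_d(\bZ)$ is
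a finite group preserving it.

Borger~\cite{Borger} predicted that all $\Lambda$-schemes of finite type come
from toric varieties, and he expressed the hope of proving a toric
uniformization theorem. As far as we know, none has appeared;
compare~\cite{Machida}. What he proved is that the cohomology of a smooth proper
$\Lambda$-scheme is of abelian Artin--Tate type and that every $\Lambda$-scheme
has a cyclotomic point. Earlier, Clauwens~\cite{Clauwens} had classified the
$\Lambda$-structures on $\bZ[x]$. The sequel~\cite{BdS2} to~\cite{BdS} extends
the zero-dimensional theory to number fields and applies it to periodic loci.
There are also related results about one or two endomorphisms. Achinger,
Witaszek and Zdanowicz~\cite{AWZ} study a conjectural description of the smooth
projective varieties with a single Frobenius lift. Dinh and Sibony~\cite{DS}
study commuting endomorphisms of $\bP^d$ by means of Poincar\'e linearization,
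which we also use. Ji, Xie and Zhang~\cite{JXZ} prove that an endomorphism of an
affine variety has an iterate dominated by an endomorphism of a torus, provided
it almost preserves a dense set of cyclotomic integral points whose conjugates
are uniformly bounded. We have no such bound at the outset, nor any control on
the degrees of the $\psi_p$, and our method is different from theirs.

The first section contains preliminaries and the sufficiency of the condition in
theorem~\ref{thm-A}. In the second, we use canonical coordinates at one prime,
together with the Kronecker--Weber theorem, to find a point at which the
differential of $\psi_m$ is multiplication by $m$. In the third, we linearize
all the $\psi_m$ at this point. The exponentials of the linearizing coordinates
are integral at almost every prime, and an algebraicity criterion of the kind
due to the Chudnovskys~\cite{CC}, Andr\'e~\cite{Andre} and Bost~\cite{Bost} then
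produces a dominant map from a torus. The fourth section deals with the finitely
many primes discarded on the way, and the fifth proves theorem~\ref{thm-C}. The
last completes the proofs of theorems~\ref{thm-A} and~\ref{thm-D}.

We do not treat non-separated schemes, algebraic spaces, nilpotent structure, or
the analogues over other number fields.

\section{Basics}

Let $\zpos$ be the multiplicative monoid of positive integers. We define
$\psi_n$ for $n\in\zpos$ by multiplicativity, and we write $[n]$ for the $n$-th
power map of a torus or toric scheme. A \emph{$\Lambda$-scheme away from $N$} is
defined in the same way as a $\Lambda$-scheme, but over $\bZ[1/N]$ and with
$\psi_p$ given only for $p\nmid N$. To \emph{enlarge $N$} is to replace it by a
multiple and restrict the structure. A reduced flat closed subscheme stable
under the $\psi_p$ inherits a structure of the same kind.

The map $\psi_p$ is the identity on the space underlying $X_p$. So it acts on
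the local rings of $X$ at the points of $X_p$, and it is quasi-finite near
$X_p$. If $X$ is integral, every component of $X_p$ has the same dimension as
$X_\bQ$. We use Zariski's main theorem in the following form: a separated
birational morphism of finite type between integral noetherian schemes, with
normal target, is an isomorphism over the image of its quasi-finite locus, and
this image is open.

For each $p$ we fix an embedding $\qbar\sub\bC_p$, and inertia groups and
Frobenius elements at $p$ refer to it. A point of $X(\bC_p)$ is \emph{integral}
if it extends to the valuation ring of $\bC_p$. For $m$ prime to $c$, we write
$\sigma_m$ for the automorphism $\zeta_c\mapsto\zeta_c^m$ of $\bQ(\zeta_c)$.
``Almost all'' means all but finitely many.

In the next three lemmas, $X$ is a $\Lambda$-scheme away from $N$ and
$p\nmid N$. The first is standard.

\begin{lemma}\label{teich}
\begin{enumerate}
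\item Each $\bar x\in X(\bF_{p^n})$ has a lift
$\tau(\bar x)\in X(W(\bF_{p^n}))$, its Teichm\"uller lift, on which $\psi_p$
acts as the Frobenius automorphism of $W(\bF_{p^n})$.
\item If $y$ is an integral point with reduction $\bar x$, then $\psi_p^{nk}y$
tends to $\tau(\bar x)$ as $k\to\infty$. In particular, an integral point that
is periodic under $\psi_p$ is a Teichm\"uller lift.
\item For $n\geq 1$ and $k\geq0$, the set $\Theta(n,k)$ of integral points $y$
with $\psi_p^{n+k}y=\psi_p^ky$ is a finite subset of $X(\qbar)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be the local ring of $X$ at $\bar x$. It is torsion free and has a
Frobenius lift, so the map $R\to\bF_{p^n}$ lifts to an equivariant map
$R\to W(\bF_{p^n})$. This gives (i). For two integral points $y,y'$ with the
same reduction, let $I(y,y')$ be the ideal generated by the differences
$a(y)-a(y')$, for $a\in R$. It is a proper principal ideal, and the congruence
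$\psi_p(a)\equiv a^p$ gives $I(\psi_py,\psi_py')\sub I(y,y')^p+pI(y,y')$. This
proves (ii). Finally, the equalizer of $\psi_p^{n+k}$ and $\psi_p^k$ has finite
fiber over $p$. It is therefore quasi-finite over $\bZ$ near that fiber, and
(iii) follows.
\end{proof}

The following is the argument of~\cite[2.2]{BdS}.

\begin{lemma}\label{finite-orbit}
Let $\Omega\sub X(\qbar)$ be a finite set stable under the $\psi_m$. Then
$\Omega$ is Galois stable and defined over a cyclotomic field, and $\psi_\ell$
acts on it as $\sigma_\ell$ for almost all primes $\ell$.
\end{lemma}

\begin{proof}
Let $\Omega'$ be the union of the conjugates of $\Omega$. For almost all $\ell$,
the points of $\Omega'$ are integral at $\ell$ and have distinct reductions, and
then $\psi_\ell$ acts on $\Omega'$ as does any Frobenius element at $\ell$. By
Chebotarev's theorem, every element of $G_\bQ$ acts as some $\psi_\ell$. Hence
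$\Omega'=\Omega$ and the Galois action is abelian. Now apply the
Kronecker--Weber theorem.
\end{proof}

\begin{lemma}\label{components}
\begin{enumerate}
\item Let $Z\sub X$ be an integral flat closed subscheme that meets $X_p$. Then
the closure of $\psi_p(Z)$ contains $Z_p$ and has the same dimension as $Z$.
\item Each irreducible component of $X$ is stable under $\psi_\ell$ for almost
all $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The closure in (i) is integral and flat, and it contains $\psi_p(Z_p)=Z_p$. This
gives the statement on dimensions. For almost all $\ell$, a component $Z$ has a
point over $\ell$ that lies on no other component. The closure of $\psi_\ell(Z)$
is irreducible and contains this point, so it lies in $Z$.
\end{proof}

\begin{lemma}\label{backward}
Let $Z$ be a non-empty closed subset of a split torus over a field. Suppose that
$[m]^{-1}Z\sub Z$ for some $m>1$ invertible in the field. Then $Z$ is the whole
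torus.
\end{lemma}

\begin{proof}
For every $k$, the set $Z$ contains a coset of the kernel of $[m^k]$. A non-zero
Laurent polynomial whose exponents are distinct modulo $m^k$ cannot vanish on
such a coset, by the independence of characters.
\end{proof}

We can now prove that the condition in theorem~\ref{thm-A} is sufficient. The
main step is a variant of Fatou's lemma on rational power series.

\begin{prop}\label{sufficiency}
Let $K\sub\prod_j\bQ[M_j]$ be a finite extension as in theorem~\ref{thm-A}. Then
$A=K\cap\prod_j\bZ[M_j]$ is an integral $\Lambda$-model of $K$.
\end{prop}

\begin{proof}
Put $B=\prod_j\bZ[M_j]$. Since $A\cap pB=pA$, the ring $A$ is a $\Lambda$-ring,
and clearly $\bQ\tn A=K$. It is enough to show that $B$ is integral over $A$.
For then $A$ is finitely generated by the Artin--Tate lemma, and $\Spec A$ is
full because $\Spec B$ is.

Suppose some factor $\bZ[M]$ is not integral over $A$. Then there are a map
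$\beta\colon\bZ[M]\to L$ to a finitely generated field and a valuation ring
$\cO$ of $L$ containing $\beta(A)$ but not $\beta(M)$. The overrings of $\cO$
form a finite chain. Replace $L$ by the residue field of the smallest one that
contains $\beta(M)$, and $\cO$ by the image of the preceding one. We may thus
assume that $\cO$ has rank one.

Let $a\in A$ have component $\sum c_mm$ in $\bZ[M]$. Since $A$ is stable under
the operations $\lambda^i$, the series
\[
\beta\Big(\sum_i\lambda^i(a)t^i\Big)=\prod_{\xi\in L^*}(1+\xi t)^{c_\xi},
\qquad c_\xi=\sum_{\beta(m)=\xi}c_m\in\bZ,
\]
lies in $1+t\cO[[t]]$. It therefore has no zero or pole in the open unit disk,
and so $c_\xi=0$ whenever $|\xi|>1$. Now consider the map from $\bQ[M]$ to the
group algebra $\bQ[L^*]$ that sends $m$ to $[\beta(m)]$ if $\beta(m)\neq0$, and
to $0$ otherwise. We have shown that it takes $K$ into the span of the $[\xi]$
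with $|\xi|\leq1$. If $|\beta(m)|>1$, then $[\beta(m)]$ is not integral over
this span, because the leading term of a monic equation could not cancel. This
contradicts the finiteness of $\bQ[M]$ over $K$.
\end{proof}

\section{Multipliers}

In this section and the next, $X$ is an integral $\Lambda$-scheme away from $N$,
and $d=\dim X_\bQ$. We begin with a form of Dwork's lemma.

\begin{lemma}\label{dwork}
Let $\cO$ be a flat $\bZ_{(p)}$-algebra with a Frobenius lift $\sigma$. Let $F$
be a $\sigma$-semilinear Frobenius lift on $\cO[[t_1,\dots,t_d]]$ with
$F(t_i)\equiv pt_i\bmod (t)^2$. Suppose $z\in\cO[1/p][[t]]$ has constant term
zero, has linear term defined over $\cO$, and satisfies $F(z)=pz$. Then
$\exp(z)\in\cO[[t]]$.
\end{lemma}

\begin{proof}
The series $q=\exp(z)$ satisfies $F(q)=q^p$. Let $n\geq 2$, and suppose that the
part $q_0$ of $q$ of degree less than $n$ is integral. Let $h$ be the part of
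degree $n$. Then $ph-p^n\sigma(h)$ is the part of degree $n$ of $F(q_0)-q_0^p$,
which is divisible by $p$. So $h-p^{n-1}\sigma(h)$ is integral, and hence so is
$h$.
\end{proof}

The point of the next lemma is that $N$ does not depend on $k$.

\begin{lemma}\label{normalization}
Let $f$ be a dominant endomorphism of $X$ commuting with the $\psi_m$, and let
$L$ be the function field of $X$. For $k\geq0$, let $\pi_k\colon X_k\to X$ be
the normalization of $X$ in the extension $(f^k)^*\colon L\to L$. After $N$ is
enlarged, the action of the $\psi_m$ on $L$ makes every $X_k$ a $\Lambda$-scheme
away from $N$.
\end{lemma}

\begin{proof}
Choose a dense open $U\sub X$ such that $U$ and $f^{-1}(U)$ are smooth over
$\bZ$ and $f^{-1}(U)\to U$ is finite. Enlarge $N$ so that for $\ell\nmid N$, the
fiber $X_\ell$ is non-empty and $U_\ell$ is dense in it. Then $\psi_\ell$ is
dominant by~\ref{components}. Since it commutes with $f$, it lifts to $X_k$.

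Let $\mathcal V$ be the set of local rings of $X$ at the generic points of
$X_\ell$. They are discrete valuation rings with uniformizer $\ell$, and
$\psi_\ell$ is a Frobenius lift on each. By the choice of $U$, a valuation ring
of $L$ that lies over a member of $\mathcal V$ under $f^*$ is itself in
$\mathcal V$. By induction the same is true for $(f^k)^*$. So the local rings of
$X_k$ at the generic points of its fiber over $\ell$ belong to $\mathcal V$.
Since $X_k$ is normal, this fiber is reduced. On it, $\psi_\ell$ agrees with the
Frobenius map at the generic points, and hence everywhere.
\end{proof}

Taking $k=0$, we see that the normalization of $X$ is a $\Lambda$-scheme away
from some $N$.

\begin{prop}\label{multipliers}
Suppose $X$ is normal. After $N$ is enlarged, there are an integer $r\mid N$ and
a smooth point $x\in X(\bQ(\zeta_r))$ such that for all $m$ prime to $N$,
\begin{enumerate}
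\item $\psi_mx=\sigma_mx$, and
\item if $m\equiv1\bmod r$, then $\psi_m$ acts on the cotangent space at $x$ as
multiplication by $m$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: canonical coordinates.} This step is well known;
see~\cite{Deligne} and~\cite{MS}. Choose $p\nmid N$ such that $X$ is smooth over
$\bZ$ at some point of $X_p$, and put $W=W(\bar\bF_p)$. On the smooth locus, the
differential of $\psi_p$ is divisible by $p$. In formal coordinates we have
$\psi_p^*t_i=t_i^p+pg_i$, and modulo $p$ the determinant of $d\psi_p/p$ is given
by $\bigwedge_i(t_i^{p-1}dt_i+dg_i)$. This form differs from
$(t_1\cdots t_d)^{p-1}dt_1\wedge\dots\wedge dt_d$ by an exact form, so it is not
zero. Thus there is a smooth point $\bar x\in X(\bF_{p^n})$, for some $n$, at
which $d\psi_p/p$ is invertible. Put $x=\tau(\bar x)$.

Let $R$ be the completed local ring of $X_W$ at $\bar x$, let $I\sub R$ be the
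ideal of $x$, and let $F$ be the Frobenius lift on $R$ induced by $\psi_p$ and
the Frobenius automorphism of $W$. Then $F$ preserves $I$, and $F/p$ is a
semilinear bijection of $I/I^2$. Since $\bar\bF_p$ is algebraically closed,
$I/I^2$ has a basis fixed by $F/p$. So we can write $R=W[[t_1,\dots,t_d]]$ with
$I=(t)$ and $F(t_i)\equiv pt_i\bmod I^2$. Solving degree by degree, we see that
each $\bQ_p$-linear combination of the $t_i$ is the linear term of a unique
$z\in W[1/p][[t]]$ with constant term zero and $F(z)=pz$, and that there are no
other such $z$. Let $z_i$ correspond to $t_i$, and put $q_i=\exp(z_i)$.
By~\ref{dwork}, we have $R=W[[q_1-1,\dots,q_d-1]]$.

Suppose $\psi_m$ fixes $x$. Then it acts $W$-linearly on $R$ and commutes with
$F$. So its matrix $M_m$ on $I/I^2$ has entries in $\bZ_p$, it acts on the $z_i$
by the same matrix, and
\[
\psi_m^*q_i=\prod_jq_j^{(M_m)_{ij}}.
\]

\emph{Step 2: the Galois action.} For $\zeta\in\mu_{p^\infty}^d$, let $y_\zeta$
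be the integral point with reduction $\bar x$ at which $q=\zeta$. The map
$f=\psi_p^n$ fixes $x=y_1$, and its matrix is divisible by $p$. So if
$\zeta^{p^k}=1$, then $f^ky_\zeta=x$, and $y_\zeta$ lies in the finite set
$\Theta(n,nk)$. This set is stable under all the $\psi_m$,
so~\ref{finite-orbit} applies to it. In particular, the $y_\zeta$ are defined
over cyclotomic fields, and (i) holds for suitable $N$.

The field $\bQ(x)$ is unramified at $p$. An element of $G_{\bQ(x)}$ acts on
$\Theta(n,nk)$ as some $\psi_\ell$, and this $\psi_\ell$ fixes $x$. By step~1,
it acts on the $y_\zeta$ through an endomorphism of the group $\mu_{p^k}^d$.
Hence $G_{\bQ(x)}$ acts on the $y_\zeta$ through a continuous homomorphism
$\rho\colon H\to\GL_d(\bZ_p)$, where $H\sub\zhat^*$ is an open subgroup
containing $\bZ_p^*$. Since the $q_i$ are defined over $W$, inertia at $p$ acts
by $\sigma y_\zeta=y_{\sigma\zeta}$. In other words, $\rho(u)=u$ for
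$u\in\bZ_p^*$.

Choose $r$ prime to $p$ such that the group
$H_r=\{u\in\zhat^*: u_p=1,\ u\equiv1\bmod r\}$ lies in $H$ and $\rho(H_r)$ is
trivial modulo $p^2$. Then $\rho(H_r)$ is a torsion-free pro-$p$ group. But
$H_r$ is a product of open subgroups of the $\bZ_\ell^*$ with $\ell\neq p$, and
the pro-$p$ quotients of these are finite. So $\rho(H_r)=1$, and
\begin{equation}\label{eq-galois}
\sigma y_\zeta=y_{\sigma\zeta}\qquad
\text{for all }\zeta\text{ and all }\sigma\in G_{\bQ(\zeta_r)}.
\end{equation}

\emph{Step 3: uniformity in $\zeta$.} Enlarge $N$ so that $rp\mid N$, so that
\ref{normalization} holds for $f$, and so that for each $\ell\nmid N$, the point
$x$ is integral at $\ell$ and $\psi_\ell$ acts on $\Theta(n,n)$ as
$\sigma_\ell$. Let $m\equiv1\bmod r$ be prime to $N$. Then $\psi_m$ fixes $x$,
and (\ref{eq-galois}) gives $\psi_my_\zeta=y_{\zeta^m}$ when $\zeta^p=1$. So
$M_m$ is invertible modulo $p$, and hence $\psi_m$ permutes the $y_\zeta$ with
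$\zeta^{p^k}=1$, for every $k$. It follows that each $y_\zeta$ is periodic under
$\psi_\ell$ for every prime $\ell\nmid N$.

Fix such an $\ell$, and suppose $\zeta^{p^k}=1$. Since $X$ is normal, we have
$f^k=\pi_k\circ\iota$, where $\iota\colon X\to X_k$ is birational and commutes
with $\psi_\ell$. The point $\iota(y_\zeta)$ lies over $x$, and $\pi_k$ is
finite, so this point is integral at $\ell$. It is also periodic under
$\psi_\ell$. By~\ref{teich} applied to $X_k$, we have
$\iota(\psi_\ell y_\zeta)=\iota(\sigma y_\zeta)$ for any Frobenius element
$\sigma$ at $\ell$. Now $f^k$ is quasi-finite at $y_\zeta$, because this point
is integral at $p$. So $\iota$ is quasi-finite there too, and Zariski's main
theorem gives $\psi_\ell y_\zeta=\sigma y_\zeta$.

Therefore $\psi_m$ acts on all the $y_\zeta$ as the product of Frobenius
elements at the prime factors of $m$. When $m\equiv1\bmod r$, this product lies
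in $G_{\bQ(\zeta_r)}$, and (\ref{eq-galois}) gives $\psi_my_\zeta=y_{\zeta^m}$
for all $\zeta$. Thus $M_m=m$.
\end{proof}

\section{Algebraicity}

The following lemma is a special case of Andr\'e's criterion~\cite{Andre}. We
include the proof, which is short in this case.

\begin{lemma}\label{algebraicity}
Let $E\sub\bC$ be a number field. Let $y\in\cO_E[1/N][[s_1,\dots,s_d]]$ have
constant term zero and converge near the origin at every place of $E$. If
$y(e^{z_1}-1,\dots,e^{z_d}-1)$ is the germ of a meromorphic function on $\bC^d$,
then $y$ is algebraic over $E(s_1,\dots,s_d)$.
\end{lemma}

\begin{proof}
We may assume $d\geq1$. There is an integer $C\geq1$ such that the coefficients
of $y(Cs)$ are algebraic integers, and there is a polydisk of radius at most $1$
on which $|y|\leq1$ in every complex embedding. Below, $c_1,c_2,c_3$ denote
positive constants depending only on $y$ and $E$.

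Let $D$ be large, and let $n_0$ be the largest integer with
$2n_0^d\leq D^{d+1}$. By Siegel's lemma, there is a non-zero
$P\in\cO_E[s_1,\dots,s_d,Y]$, of degree less than $D$ in each variable, such
that $\Delta=P(s,y(s))$ vanishes to order at least $n_0$ and all conjugates of
the coefficients of $P$ are at most $e^{c_1n_0}$ in absolute value. Suppose $y$
is transcendental. Then $\Delta$ has finite order $n\geq n_0$. Let $\alpha$ be a
non-zero coefficient of $\Delta$ in degree $n$. Then $C^n\alpha$ is an algebraic
integer, and by Cauchy's estimate its conjugates grow at most exponentially in
$n$. Hence $|\alpha|\geq e^{-c_2n}$.

Write $y(e^z-1)=g/h$, with $g$ and $h$ entire and $h(0)=1$. The function
$h^D\Delta(e^z-1)$ is entire, and its part of lowest degree is that of $\Delta$.
On the polydisk of radius $R$ it is bounded by $e^{c_3n}B(R)^D$, where $B(R)$
does not depend on $D$. So $|\alpha|\leq e^{c_3n}B(R)^DR^{-n}$. Taking
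$R=e^{c_2+c_3+1}$, we obtain $e^n\leq B(R)^D$. This is false for large $D$,
because $n_0/D\to\infty$.
\end{proof}

Let us call a morphism $\phi$ from a split torus over $\qbar$ to $X_{\qbar}$
\emph{admissible} if it is defined over a cyclotomic field and
\[
\psi_\ell\circ\phi=\phi^{\sigma_\ell}\circ[\ell]
\]
for almost all primes $\ell$. Taking the torus to be trivial, we obtain the
notion of an admissible point. Teichm\"uller lifts are admissible,
by~\ref{teich} and~\ref{finite-orbit}. Admissibility is preserved by Galois
conjugation, by composition with $\psi_m$, and by precomposition with $[m]$ or
with translation by a torsion point. The values of an admissible map at torsion
points are admissible.

\begin{thm}\label{generic}
There is a generically finite admissible map
$\phi\colon T_{\qbar}\to X_{\qbar}$, where $T=\Gm^d$.
\end{thm}

\begin{proof}
We may assume that $X$ is normal. Take $x$ and $r$ as in~\ref{multipliers}, and
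put $E=\bQ(\zeta_r)$. For $m$ prime to $N$, the endomorphism
$\Psi_m=\psi_m^*\tn\sigma_m$ acts on the local ring of $X_E$ at $x$. Let $\m$ be
the maximal ideal. The operators $\Psi_m/m$ on $\m/\m^2$ are multiplicative in
$m$ and trivial for $m\equiv1\bmod r$. So they define a semilinear action of
$\Gal(E/\bQ)$, and by Hilbert's theorem~90 they fix a basis. Lift it to
$t_1,\dots,t_d\in\m$. Also choose $a_1,\dots,a_e\in\m$ generating the coordinate
ring of a connected affine neighborhood of $x$.

Put $\cO=\bZ[1/N][\zeta_r]$. Enlarge $N$ so that $x$ extends to a section of the
smooth locus of $X_\cO$, along which the $a_j$ are regular and the $t_i$ are
coordinates. The completion along this section is $\cO[[t]]$, and $\Psi_\ell$ is
a Frobenius lift on it for each $\ell\nmid N$.

Fix $b>1$ with $b\equiv1\bmod N$. The operator $\Psi_b$ is $E$-linear, and there
are unique series $z_i\in E[[t]]$ with $z_i\equiv t_i\bmod(t)^2$ and
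$\Psi_bz_i=bz_i$. By uniqueness and commutativity,
\begin{equation}\label{eq-linear}
\Psi_mz_i=mz_i\qquad\text{for all $m$ prime to $N$.}
\end{equation}
Applying~\ref{dwork} at each $\ell\nmid N$, we see that $s_i=\exp(z_i)-1$ lies
in $\cO[[t]]$. Hence $\cO[[t]]=\cO[[s]]$, and $a_j=y_j(s)$ for some
$y_j\in\cO[[s]]$.

We claim that the $y_j$ converge near the origin at every place $v$ of $E$. This
needs proof only when $v$ is infinite or divides $N$. The expansions of the
$a_j$ in $t$ converge, as does $g(t)=\Psi_bt=bt+\cdots$, and $z=\log(1+s)$. So
it is enough to consider the series $u$ defined by $t=u(z)$. It satisfies
$u(bz)=g(u(z))$. At an infinite place, $u$ converges by Poincar\'e's
linearization theorem. At $v\mid N$, we can rescale the coordinates so that $g$
has $v$-integral coefficients. Let $u_k$ be the part of $u$ of degree $k$. Then
$(b^k-b)u_k$ is an integral combination of products of components of
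$u_{k_1},\dots,u_{k_j}$, where $j\geq2$ and $\sum k_i=k$. Put
$D_k=\prod_{i=1}^{k-1}(b^i-1)$. Gaussian multinomial coefficients are integers,
so $D_{k_1}\cdots D_{k_j}$ divides $D_{k-j+1}$ and hence $D_{k-1}$. Since $b$ is
a unit at $v$, it follows by induction that $D_ku_k$ is $v$-integral. Finally
$v(b^i-1)\leq v(i)+O(1)$, so $v(D_k)=O(k)$. This proves the claim.

Embed $E$ in $\bC$ and view $u$ as a germ of a map $(\bC^d,0)\to(X(\bC),x)$. The
formula $u(z)=\psi_b^k(u(z/b^k))$ extends it to a holomorphic map
$u\colon\bC^d\to X(\bC)$. The functions $a_j\circ u$ are meromorphic on $\bC^d$,
so by~\ref{algebraicity} they are algebraic over $\bC(e^{z_1},\dots,e^{z_d})$.
Translation by $2\pi i\bZ^d$ permutes the finitely many meromorphic roots of
their minimal polynomials. So there is an $n\geq1$ such that all the
$a_j\circ u$, and hence $u$, are invariant under $2\pi in\bZ^d$. We can then
write $u(nz)=\phi(e^z)$ with $\phi\colon T(\bC)\to X(\bC)$ holomorphic.

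Each $a_j\circ\phi$ is meromorphic on $T(\bC)$ and algebraic over $\bC(T)$.
After multiplication by a polynomial it is integral over the polynomial ring. It
then extends to an entire function of polynomial growth, that is, to a
polynomial. So $\phi$ is a rational map, and being holomorphic, it is a
morphism. It is \'etale at $1$, and it is defined over $E$ because its Taylor
expansion at $1$ is. By (\ref{eq-linear}), it is admissible.
\end{proof}

\section{The remaining primes}

Let $X$ now be a $\Lambda$-scheme, and fix a prime $p$. We say that an
admissible map $\phi$ is of \emph{Frobenius type} if
$\psi_p\circ\phi=\phi^\sigma\circ[p]$ for every Frobenius element $\sigma$ at
$p$. This property is preserved by Galois conjugation, and it holds for
Teichm\"uller lifts at $p$. Points of Frobenius type are fixed by inertia. If
$t$ is a torsion point of order prime to $p$, then
$\sigma(\phi(t))=\phi^\sigma(t^p)$. So if $\phi$ is of Frobenius type, then so
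is $\phi(t)$ for every such $t$. Conversely, $\phi$ is of Frobenius type as soon
as $\phi(t)$ is for a Zariski dense set of such $t$.

\begin{lemma}\label{preimages}
Let $\phi$ be a generically finite admissible map, and let $Z$ be the closure of
its image in $X_\bQ$. There is a dense open $Z^\circ\sub Z$ with the following
property. For each $e$ there is a $j$ such that every admissible point
$y\in Z^\circ(\qbar)$ with at most $e$ conjugates under inertia at $p$ has the
form $\phi^\sigma(t)$, where $\sigma\in G_\bQ$ and $t^{p^j}$ is a torsion point
of order prime to $p$.
\end{lemma}

\begin{proof}
Let $E$ be a cyclotomic field of definition of $\phi$. Choose $Z^\circ$ so that
the map $T_E\to Z$ is finite and surjective over it, with at most $D$ points in
each geometric fiber. Write $y=\phi^\sigma(t)$. There is a prime $\ell$ with
$\psi_\ell y=y$ and $\psi_\ell\circ\phi^\sigma=\phi^\sigma\circ[\ell]$. Then
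$[\ell]$ preserves the finite set $(\phi^\sigma)^{-1}(y)$, so $t$ is a torsion
point. It has at most $eD$ conjugates under inertia, and this bounds the power
of $p$ dividing its order.
\end{proof}

\begin{prop}\label{frobenius-type}
Let $\phi$ be an admissible map such that the closure of its image in $X$ meets
$X_p$. Then $\psi_p^k\circ\phi$ is of Frobenius type for some $k$.
\end{prop}

\begin{proof}
Let $Z_k$ be the closure in $X$ of the image of $\psi_p^k\circ\phi$. Each $Z_k$
meets $X_p$, and there is a finite set of primes outside of which every
$\psi_\ell$ preserves every $Z_k$. Since $X$ is noetherian, the closure $Z$ of
$\bigcup_{k\geq k_0}Z_k$ is independent of $k_0$ when $k_0$ is large. Then
$\psi_p(Z)$ is dense in $Z$, so $\psi_p$ permutes the generic points of $Z$. Fix
an irreducible component $Z'$ of $Z$. The $Z_k$ that lie in $Z'$ have dense
union in $Z'$. In particular, $Z'$ meets $X_p$.

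We first show that Teichm\"uller lifts are dense in $Z'$. Let $Z''$ be the union
of the components in the cycle of $Z'$ under $\psi_p$. They all have the same
dimension, and $\psi_p$ is a Frobenius lift on $Z''$. The closure of the set of
Teichm\"uller lifts in $Z''$ is flat and contains $Z''_p$. For reasons of
dimension it contains a component of $Z''$. Since it is stable under $\psi_p$,
it is all of $Z''$.

By~\ref{components} and~\ref{generic}, there is a generically finite admissible
map $\phi'$ dominating $Z'$. Apply~\ref{preimages} to it with $e=1$. Only
finitely many conjugates of $\phi'$, and finitely many $p$-primary parts of $t$,
can occur. So after conjugating $\phi'$ and translating it by a point of
$p$-power order, we may assume that $\phi'(t)$ is a Teichm\"uller lift for a
dense set of torsion points $t$ of order prime to $p$. Then $\phi'$ is of
Frobenius type.

Now take $k$ such that $Z_k$ lies in $Z'$ and meets the open set given
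by~\ref{preimages} for $\phi'$. For a dense set of torsion points $t$ of order
prime to $p$, the admissible point $\psi_p^k\phi(t)$ lies in this open set. Its
number of conjugates under inertia is bounded by the degree of a field of
definition of $\phi$. So there is a $j$, independent of $t$, such that
$\psi_p^k\phi(t)=\phi''(t')$, where $\phi''$ is a conjugate of $\phi'$ and
$t'^{p^j}$ has order prime to $p$. Then $\psi_p^{j+k}\phi(t)$ is the value at
$t'^{p^j}$ of another conjugate of $\phi'$, and so it is of Frobenius type.
Hence $\psi_p^{j+k}\circ\phi$ is of Frobenius type.
\end{proof}

Call a $\Lambda$-map $\Phi\colon(\mu_r\times T)_\bQ\to X_\bQ$
\emph{non-degenerate} if its restriction to each irreducible component is
generically finite onto its image and this image has full closure in $X$.

\begin{prop}\label{all-primes}
Let $Z$ be a full irreducible component of $X$, and let $T$ be the split torus
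of the same dimension as $Z_\bQ$. For all sufficiently divisible $r$, there is a
non-degenerate $\Lambda$-map $\Phi\colon(\mu_r\times T)_\bQ\to X_\bQ$ such that
the closure of its image contains $Z_\bQ$.
\end{prop}

\begin{proof}
By~\ref{components} and~\ref{generic}, there is a generically finite admissible
map $\phi$ from $T$ to $Z$, defined over $\bQ(\zeta_c)$, say. Consider the set
of formal expressions $\phi'\circ[n]^{-1}$, where
$\phi'\colon T_{\qbar}\to X_{\qbar}$ is a morphism and $\phi'\circ[n]^{-1}$ is
identified with $(\phi'\circ[m])\circ[mn]^{-1}$. The monoid $G_\bQ\times\zpos$
acts on it, the first factor by conjugation and the second by
$n\cdot\phi'=\psi_n\circ\phi'\circ[n]^{-1}$. Let $S$ be the orbit of $\phi$. The
Galois action on $S$ factors through the quotient $(\bZ/c\bZ)^*$ of $\zhat^*$.
We will show that the whole action factors through $\zhat^\circ$, as it does
in~\cite{BdS}.

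Let $\sigma^{(p)}\in\zhat^*$ have component $1$ at $p$ and component $p$
elsewhere. The Frobenius elements at $p$ have image $\sigma^{(p)}\bZ_p^*$ in
$\zhat^*$. Let $\varpi_p$ be the operator $(\sigma^{(p)})^{-1}p$ on $S$.
By~\ref{frobenius-type}, there is a $k_p\geq0$ such that both $\varpi_p$ and
$\bZ_p^*$ act trivially on $\varpi_p^{k_p}S$. Since $\phi$ is admissible, we can
take $k_p=0$ for almost all $p$. Let $up^a\in\bZ_p$, with $u\in\bZ_p^*$, act on
$S$ as $u\varpi_p^a$, and let $0$ act as $\varpi_p^{k_p}$. This is an action of
the multiplicative monoid of $\bZ_p$, and it factors through reduction modulo
$p^{k_p}c$. These actions commute, so together they give an action of the
multiplicative monoid of $\bZ/r\bZ$, for any multiple $r$ of
$c\prod_pp^{k_p}$. By construction, it induces the given actions of $G_\bQ$ and
$\zpos$.

In particular, $S$ is finite. Replacing $\phi$ by a suitable $\phi\circ[n]$, we
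may assume that the elements of $S$ are morphisms. Define
\[
\Phi(\zeta_r^a,t)=(a\cdot\phi)(t)\qquad(a\in\bZ/r\bZ).
\]
This map commutes with $G_\bQ$, so it is defined over $\bQ$. It commutes with
$\psi_n$, because $\psi_n\circ(a\cdot\phi)=(na\cdot\phi)\circ[n]$. For
$a\in\zpos$ we have $(a\cdot\phi)\circ[a]=\psi_a\circ\phi$, and so $\Phi$ is
non-degenerate by~\ref{components}.
\end{proof}

\section{Toric models}

We continue to let $X$ be a $\Lambda$-scheme. For a cone $\kappa$ of a fan
$\Sigma$, let $Y_\kappa\sub Y_\Sigma$ be the corresponding affine chart and
$O_\kappa$ the corresponding orbit. We first work in characteristic zero.

\begin{prop}\label{proper}
Let $E$ be a number field, and let $\phi\colon T_E\to X_\bQ$ be a morphism such
that $\psi_m\circ\phi=\phi\circ[m]$ for all $m\equiv1\bmod N$. For every
sufficiently fine smooth complete fan $\Sigma$, the domain of definition
$V\sub Y_{\Sigma,E}$ of $\phi$ is a union of orbits, and
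$\phi\colon V\to X_\bQ$ is proper.
\end{prop}

\begin{proof}
Let $Z$ be the closure of the image of $\phi$. Choose a compactification
$\bar Z$ of $Z$ and a birational morphism to $\bar Z$ from a subvariety of some
$\bP^n$. The induced rational map from $T_E$ to $\bP^n$ is given by Laurent
polynomials $f_0,\dots,f_n$. Take $\Sigma$ so fine that the function
$\lambda\mapsto\min_\nu\langle\lambda,\nu\rangle$ is linear on each cone, where
$\nu$ runs over the exponents occurring in the $f_i$. Then for each cone
$\kappa$, we can divide the $f_i$ by a monomial so that they are regular on
$Y_\kappa$ and do not all vanish identically on $O_\kappa$. So as a rational map
to $\bar Z$, the map $\phi$ is defined at the generic point of every orbit.

Let $m\equiv1\bmod N$. If $\phi$ is defined at $y$, then so is
$\phi\circ[m]=\psi_m\circ\phi$. Since $[m]$ is finite and flat, $\phi$ is then
defined at $[m]y$. Thus $[m]V\sub V$, and applying~\ref{backward} to the
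complement of $V$ in each orbit, we see that $V$ is a union of orbits.

By the valuative criterion~\cite[Tag 0208]{Stacks}, it remains to show that a
discrete valuation $v$ of $E(T)$ with a center on $Z$ has a center on $V$.
Define $\lambda$ by $v(t^\nu)=\langle\lambda,\nu\rangle$, and let $v_\lambda$ be
the monomial valuation, which takes $\sum c_\nu t^\nu$ to
$\min_{c_\nu\neq0}\langle\lambda,\nu\rangle$. If $\kappa$ is the cone containing
$\lambda$ in its relative interior, the center of $v$ on $Y_{\Sigma,E}$ lies in
$O_\kappa$, and the center of $v_\lambda$ is the generic point of $O_\kappa$. By
the two previous paragraphs, it is enough to show that $v_\lambda$ has a center
on $Z$.

Suppose it does not. Cover $Z$ by finitely many affine opens $Z_j$. On each
there is a regular function whose pullback is a quotient $g_j/h_j$ of Laurent
polynomials with $v_\lambda(g_j)<v_\lambda(h_j)$. Write
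$g=\prod_jg_j=\sum_\nu c_\nu t^\nu$, with $e$ non-zero terms. For $0\leq i<e$ we
have
\[
[m+iN]^*g=\sum_\nu (t^{N\nu})^i\,c_\nu t^{m\nu}.
\]
The Vandermonde matrix $(t^{iN\nu})$ is invertible and does not depend on $m$.
So there is a constant $C$ such that $v([m]^*g)\leq mv_\lambda(g)+C$ for
arbitrarily large $m\equiv1\bmod N$. On the other hand,
$v([m]^*h)\geq mv_\lambda(h)$ for every Laurent polynomial $h$. Hence for large
such $m$ and all $j$,
\[
v([m]^*g_j)\leq mv_\lambda(g_j)+C<mv_\lambda(h_j)\leq v([m]^*h_j).
\]
So $v\circ[m]^*$ has no center on $Z$. But the image under $\psi_m$ of the
center of $v$ is one.
\end{proof}

\subsection{}\label{rmk-nonfull}
{\em Remark.} This proof uses only the $\psi_m$ with $m$ prime to $N$. So let
$X$ be any reduced $\Lambda$-scheme away from $N$, full or not.
Apply~\ref{generic} and~\ref{proper} to each component and spread out. After $N$
is enlarged, we obtain smooth toric schemes $Y_i$ and a proper surjective map
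$\coprod_iY_i\tn\bZ[1/N][\zeta_r]\to X$ that carries $[p]\tn\sigma_p$ to
$\psi_p$ for all $p\nmid N$.

\medskip

To pass from $\bQ$ to $\bZ$, we need two lemmas. For a number field $E$, the
\emph{Gauss valuations} of $E(T)$ over $p$ are those given by the generic points
of the fiber of $T_{\cO_E}$ over $p$, normalized so that $p$ has value $1$. They
are the extensions of the Gauss valuation $w_p$ of $\bQ(T)$. Since $[p]$ is
finite and $T_{\bF_p}$ is irreducible, $w_p$ is the only valuation $w$ of
$\bQ(T)$ with $w\circ[p]^*=w_p$.

\begin{lemma}\label{gauss}
Let $w$ be a real valuation of $\bQ(T)$ with $w(p)=1$ whose residue field has
transcendence degree $d$. If the sequence $w\circ[p^k]^*$ is eventually
periodic, then $w=w_p$.
\end{lemma}

\begin{proof}
By the remark above, we may assume that $w\circ[p^n]^*=w$ for some $n\geq 1$.
Then $w$ vanishes on monomials, so it has a center $\mathfrak c$ on
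$R=\bZ[t_1^{\pm1},\dots,t_d^{\pm1}]$. Let $f\in R$ be non-zero. Since $[p]^*$ is
a Frobenius lift, there are $f_0,f_1,\ldots\in R$, the Witt components of $f$,
such that for all $k$,
\[
[p^k]^*f=\sum_{i=0}^kp^if_i^{p^{k-i}}.
\]
If every $f_i$ were in $\mathfrak c$, then $w([p^k]^*f)$ would tend to infinity,
contrary to periodicity. Let $i$ be minimal with $f_i\notin\mathfrak c$. Then
for large $k$, the element $p^{-i}[p^k]^*f$ is a $w$-unit with residue in
$R/\mathfrak c$. It follows that every element of the residue field of $w$ is
carried into the fraction field of $R/\mathfrak c$ by all large powers of the
endomorphism induced by $[p^n]^*$. This endomorphism preserves algebraic
independence. So $R/\mathfrak c$ has dimension $d$. Hence $\mathfrak c=pR$ and
$w=w_p$.
\end{proof}

\begin{lemma}\label{invariance}
Let $\Phi\colon(\mu_r\times T)_\bQ\to X_\bQ$ be a non-degenerate $\Lambda$-map.
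\begin{enumerate}
\item Every Gauss valuation of every component has a center on $X$.
\item If $y\in(\mu_r\times T)(\qbar_p)$ and $\psi_p\Phi(y)$ is integral, then
$\Phi(y)$ is integral.
\end{enumerate}
\end{lemma}

\begin{proof}
The components have function fields $L_s=\bQ(\zeta_s)(T)$, for $s\mid r$. Let
$X_s$ be the normalization in $L_s$ of the closure in $X$ of the image of the
corresponding component. It is full and finite over $X$. Put
$s'=s/\gcd(s,p)$. Then $\psi_p$ induces a finite extension $L_{s'}\to L_s$ and a
map $X_s\to X_{s'}$. The latter is finite on the fibers over $p$, because it
lies over the Frobenius map of $X_p$. So it takes generic points of these fibers
to generic points.

The valuations $w$ given by these generic points, as $s$ varies, therefore form
a finite set stable under $w\mapsto w\circ\psi_p^*$. Applying~\ref{gauss} to
their restrictions to $\bQ(T)$, we see that they are Gauss valuations. Since
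$X_s$ is full, at least one Gauss valuation of $L_s$ over $p$ has a center on
$X_s$. The $\psi_\ell$ with $\ell\nmid r$ act on $X_s$ and permute these Gauss
valuations transitively. This proves (i).

Let $X'$ be the normalization of $X_{s'}$ in $L_s$. The map $X_s\to X'$ is
birational, and it is finite on the fibers over $p$. The generic points of
$X'_p$ give valuations lying over Gauss valuations of $L_{s'}$. These are Gauss
valuations of $L_s$, so they have centers on $X_s$. Thus $X_s$ maps onto $X'_p$,
and by Zariski's main theorem, $X_s\to X'$ is an isomorphism over a neighborhood
of $X'_p$. Now let $y$ lie on the component indexed by $s$. It defines a point
of $X_s$. If $\psi_p\Phi(y)$ is integral, then so is the image of $y$ in $X'$,
because $X'$ is finite over $X$. So $y$ is integral in $X_s$, and (ii) follows.
\end{proof}

\begin{prop}\label{extension}
Let $\Sigma$ be a fan, and put $Y=\mu_r\times Y_\Sigma$. Let $V\sub Y_\bQ$ be an
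open set containing $(\mu_r\times T)_\bQ$, and let $\Phi\colon V\to X_\bQ$ be a
proper map whose restriction to $(\mu_r\times T)_\bQ$ is a non-degenerate
$\Lambda$-map. Then $\Phi$ extends to a proper $\Lambda$-map $U\to X$, where $U$
is an open sub-$\Lambda$-scheme of $Y$ with $U_\bQ=V$. Moreover:
\begin{enumerate}
\item $U$ contains $\mu_r\times T$, and its fiber over each point of $\mu_r$ is
a union of orbits;
\item if $\Phi$ is finite, then so is its extension;
\item if $X$ is affine, then $U=\mu_r\times Y_{\Sigma'}$ for a subfan $\Sigma'$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $y\in(\mu_r\times T)(\qbar_p)$, and suppose $\Phi(y)$ is integral, with
reduction $\bar x$. We claim the following.

(a) \emph{The point $y$ is integral in $Y$. If $\bar y$ is its reduction, then
$\tau(\bar y)$ lies in $V$ and $\Phi(\tau(\bar y))=\tau(\bar x)$.}

(b) \emph{If $y'\in(\mu_r\times T)(\qbar_p)$ is also integral with reduction
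$\bar y$, then $\Phi(y')$ is integral with reduction $\bar x$.}

We may work over a finite extension $L$ of $\bQ_p$. For sufficiently divisible
$n$, the sequence $\Phi(\psi_p^{nk}y)$ tends to $\tau(\bar x)$, by~\ref{teich}.
The map $V(L)\to X(L)$ is topologically proper, so a subsequence of
$\psi_p^{nk}y$ converges in $V(L)$, say to a point of $\mu_r\times Y_\kappa$.
The characters in $\kappa^\vee$ are bounded on this subsequence, so they have
absolute value at most $1$ at $y$. Thus $y$ is integral. We may now take $n$ so
that $\psi_p^{nk}y$ tends to $\tau(\bar y)$, and (a) follows. The sequence
$\psi_p^{nk}y'$ has the same limit. So $\psi_p^{nk}\Phi(y')$ tends to
$\tau(\bar x)$, and for large $k$ it is integral with reduction $\bar x$.
By~\ref{invariance}, the point $\Phi(y')$ is integral. Its reduction is
$\bar x$, since the Frobenius map is injective. This proves (b).

Let $\Gamma\sub Y\times X$ be the closure of the graph of $\Phi$. It is a
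$\Lambda$-scheme, and $\Gamma_\bQ=V$ because $\Phi$ is proper. Choose
compactifications $\bar Y$ and $\bar X$ over $\bZ$, and let $\bar\Gamma$ be the
closure of $\Gamma$ in $\bar Y\times\bar X$. By flatness, each $\bar\bF_p$-point
of $\bar\Gamma$ is the reduction of a point $(y,\Phi(y))$ with
$y\in(\mu_r\times T)(\qbar_p)$. Since our schemes are of finite type over $\bZ$,
inclusions between constructible sets can be tested on such points, as $p$
varies. By (a), we have $\Gamma=\bar\Gamma\cap(\bar Y\times X)$, so
$\Gamma\to X$ is proper. By (b), an $\bar\bF_p$-point of $\Gamma$ is the only
point of $\bar\Gamma$ over its image in $Y$. So the image $U$ of $\Gamma$ in $Y$
is open, and $\pi\colon\Gamma\to U$ is finite. It is a $\Lambda$-map and an
isomorphism over $\bQ$.

We now show that $\pi$ is an isomorphism. If it is not, there are a prime $p$
and a local section $b$ of $\pi_*\cO_\Gamma$ such that $pb$ is a section of
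$\cO_U$ and is non-zero modulo $p$. Let $q$ be the largest power of $p$ dividing
$r$, and write $Y=\mu_q\times Y'$. The fiber $Y'_p$ is reduced and homeomorphic
to $Y_p$. So there is a closed point $c\in Y'_p$ in the domain of $b$, with
residue field $k$, such that $pb$ has non-zero image in $k[\mu_q]$. The
Teichm\"uller lift of $c$ gives a $\psi_p$-equivariant surjection or, at any
rate, map
\[
\cO_{U,c}=\cO_{Y',c}[\mu_q]\longrightarrow W(k)[\mu_q].
\]
After inverting $p$, it carries $(\pi_*\cO_\Gamma)_c$ to a ring which, together
with $W(k)[\mu_q]$, generates a subring of $W(k)[1/p][\mu_q]$ that is finite
over $\bZ_p$ and on which $\psi_p$ is a Frobenius lift. By~\cite[3.1]{BdS}, every
such subring lies in $W(k)[\mu_q]$. So $pb$ maps to zero in $k[\mu_q]$, which is
a contradiction. Hence $\Gamma=U$.

For (i), choose $m>1$ that is congruent to $1$ modulo $r$ and invertible at the
given point of $\mu_r$. Since $\psi_mU\sub U$, lemma~\ref{backward} shows that
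the fiber of $U$ there is a union of orbits. By~\ref{invariance} and properness,
$U$ contains the generic points of $(\mu_r\times T)_p$ for every $p$. So it
contains $\mu_r\times T$. For (ii), note that by (a), the injective map $\tau$
takes the fiber of $U$ over $\bar x$ into $\Phi^{-1}(\tau(\bar x))$.

For (iii), fix a cone $\kappa$. The set $J$ of points of $\mu_r$ over which $U$
contains $O_\kappa$ is open. Suppose it contains the generic point of the
component $\Spec\bZ[\zeta_s]$. Then $V$ contains $Y_\kappa\tn\bQ(\zeta_s)$. So
on this component, the regular functions on $X$ pull back to
\[
\bZ[\zeta_s][\bZ^d]\cap\bQ(\zeta_s)[\kappa^\vee\cap\bZ^d]
=\bZ[\zeta_s][\kappa^\vee\cap\bZ^d].
\]
As $X$ is affine, $\Phi$ extends to $Y_\kappa\tn\bZ[\zeta_s]$. Since $\Gamma$ is
closed in $Y\times X$, this scheme maps into $U$. Thus $J$ contains every
irreducible component that it meets. But $\mu_r$ is connected, so $J$ is empty
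or all of $\mu_r$.
\end{proof}

We can now prove theorem~\ref{thm-C}. For each component $X_i$, take
$\Phi_i\colon(\mu_r\times T_i)_\bQ\to X_\bQ$ as in~\ref{all-primes}, with a
common $r$. Choose a smooth projective fan that is fine enough for~\ref{proper}
to apply to every component of $(\mu_r\times T_i)_\bQ$. Then~\ref{extension}
gives proper $\Lambda$-maps $U_i\to X$. Their images are closed and contain the
$X_i$. If $X$ is proper, then $U_i$ is proper and dense in $\mu_r\times Y_i$, so
the two are equal.

\section{Maximal models and normal $\Lambda$-schemes}

Let $A$ be a reduced finitely generated $\Lambda$-ring with full spectrum $X$.
By~\ref{extension}(iii), the schemes $U_i$ just constructed have the form
$\mu_r\times Y_{\Sigma_i}$. So $\cO(U_i)=\bZ[M_i]$, where $M_i$ is the product
of $\bZ/r\bZ$ and the finitely generated monoid of characters that are
non-negative on $\Sigma_i$. The map $\coprod_iU_i\to X$ is proper and
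surjective, so
\begin{equation}\label{eq-cover}
A\longrightarrow\prod_i\bZ[M_i]
\end{equation}
is finite and injective. This proves corollary~\ref{cor-B} and the necessity of
the condition in theorem~\ref{thm-A}. In view of~\ref{sufficiency}, the
following completes the proof of that theorem.

\begin{prop}
Let $K\sub\prod_j\bQ[M_j]$ be as in theorem~\ref{thm-A}. Then every integral
$\Lambda$-model $A$ of $K$ lies in $\prod_j\bZ[M_j]$.
\end{prop}

\begin{proof}
Let $y\colon K\to\qbar$ be a point with finite orbit under the $\psi_m$. It
extends along the finite extension (\ref{eq-cover}) attached to $A$, and the
extended point also has finite orbit. It therefore takes each monomial to zero
or a root of unity. So $y(A)$ consists of algebraic integers.

Now let $a\in A$ have component $\sum c_mm$ in $\bQ[M_j]$. Choose $s$ prime to
$r$ and a homomorphism $\bZ^d\to\bZ/s\bZ$ such that the induced map
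$M_j\to\bZ/r\bZ\times\bZ/s\bZ$ is injective on the support of this sum. We
obtain a $\Lambda$-map $A\to\bQ[\mu_{rs}]$. Its image is finitely generated and,
by the previous paragraph, integral over $\bZ$. By~\cite[3.4]{BdS}, every
sub-$\Lambda$-ring of $\bQ[\mu_{rs}]$ that is finite over $\bZ$ lies in
$\bZ[\mu_{rs}]$. So the $c_m$ are integers.
\end{proof}

We turn to theorem~\ref{thm-D}.

\begin{prop}\label{galois-cover}
Let $X$ be an integral full $\Lambda$-scheme. Then there are a dominant
$\Lambda$-map $\phi\colon T_\bQ\to X_\bQ$ and a finite group $G\sub\GL_d(\bZ)$
such that $\phi^*$ identifies the function field of $X$ with $\bQ(T)^G$.
\end{prop}

\begin{proof}
Restricting the map of~\ref{all-primes} to $\{1\}\times T$ gives a generically
finite dominant $\Lambda$-map $\phi\colon T_\bQ\to X_\bQ$. Let $R$ be an
irreducible component of $(T\times_XT)_\bC$ that dominates $X_\bC$. If $t$ is a
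torsion point and the fiber of $\phi$ through $t$ is finite, this fiber is
stable under some $[m]$ with $m>1$, and so it consists of torsion points. Hence
torsion points are dense in $R$. By Laurent's theorem~\cite{Laurent}, an
irreducible subvariety of a torus with this property is a translate of a
subtorus by a torsion point.

Put $u=\phi\circ\exp\colon\bC^d\to X(\bC)$. Let $\Pi$ be the group of maps
$\gamma(z)=Az+2\pi ib$, with $A\in\GL_d(\bQ)$ and $b\in\bQ^d$, such that
$u\circ\gamma=u$. Both projections $R\to T_\bC$ are dominant and generically
finite, so the preimage of $R$ in $\bC^d\times\bC^d$ is a union of graphs of
elements of $\Pi$. Therefore $\Pi$ acts simply transitively on a very general
fiber of $u$, and the lattice $2\pi i\bZ^d$ has index $\deg\phi$ in $\Pi$.

Replacing $T$ by its quotient by a finite subgroup, we may assume that this
lattice is the group of all translations in $\Pi$. It is then normal, so the
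linear parts $A$ form a finite subgroup $G\sub\GL_d(\bZ)$ of order $\deg\phi$.
Since $u(nz)=\psi_nu(z)$, the group $\Pi$ contains $Az+2\pi inb$ whenever it
contains $Az+2\pi ib$. Choosing $n$ with $nb\in\bZ^d$, we see that $G\sub\Pi$.
So $\phi$ is $G$-invariant and has degree $|G|$.
\end{proof}

To prove theorem~\ref{thm-D}, take $\phi$ and $G$ as in~\ref{galois-cover}, and
let $\tilde X$ be the normalization of $X$ in $\bQ(T)$. Since $X$ is normal, we
have $X=\tilde X/G$. By~\ref{proper}, there is a toric variety $V$ with a proper
birational map $g\colon V\to\tilde X_\bQ$, and $g_*\cO_V=\cO_{\tilde X_\bQ}$ by
normality. Blanchard's lemma~\cite[7.2.1]{Brion} says that an action of a
connected algebraic group descends along any proper map with this property. So
$T$ acts on $\tilde X_\bQ$, and the equivariant birational map
$T_\bQ\to\tilde X_\bQ$ is an open immersion. A normal separated variety with
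such an action is the toric variety of a fan~\cite[3.1.8]{CLS}. Thus
$\tilde X_\bQ=Y_{\Sigma,\bQ}$, and $G$ preserves $\Sigma$.

Now apply~\ref{extension} with $r=1$ to the finite map
$Y_{\Sigma,\bQ}\to X_\bQ$. It gives an open $U\sub Y_\Sigma$ and a finite
$\Lambda$-map $U\to X$. Since $U$ is normal, it equals $\tilde X$. Its
complement lies in finitely many closed fibers and is a union of boundary orbits
there. The complement is empty if $X$ is affine, by~\ref{extension}(iii). It is
also empty if $X$ is proper, since $U$ is then proper.

Conversely, any $U$ as in the theorem is stable under the power maps, and they
descend to $U/G$. They are Frobenius lifts there, because an invariant function
that is divisible by $p$ on $U$ is $p$ times an invariant function. The quotient
is connected, normal and full because $U$ is. This proves theorem~\ref{thm-D}.

\subsection{}
{\em Remark.} Borger~\cite[2.5]{Borger} asked whether $\bA^2$ has only finitely
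many $\Lambda$-structures up to isomorphism. The list above contains infinitely
many. For $n\geq2$, consider the toric ring $\bZ[u,v,w]/(uv-w^n)$ with the
involution exchanging $u$ and $v$. The invariant ring is $\bZ[s,w]$, where
$s=u+v$, and we have $\psi_3(s)=s^3-3w^ns$ and $\psi_3(w)=w^3$. Over $\bC$, the
critical values of $\psi_3$ form the curve $w(s^2-4w^n)=0$. Its only singular
point has type $D_{n+2}$, so these structures are pairwise non-isomorphic.

\begin{thebibliography}{99}

\bibitem{AWZ}
P.~Achinger, J.~Witaszek and M.~Zdanowicz, \emph{Global Frobenius liftability
I}, arXiv:1708.03777.

\bibitem{Andre}
Y.~Andr\'e, \emph{Sur la conjecture des $p$-courbures de Grothendieck--Katz et
un probl\`eme de Dwork}, in Geometric aspects of Dwork theory, de Gruyter, 2004,
55--112.

\bibitem{Borger}
J.~Borger, \emph{$\Lambda$-rings and the field with one element},
arXiv:0906.3146.

\bibitem{BdS}
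J.~Borger and B.~de~Smit, \emph{Galois theory and integral models of
$\Lambda$-rings}, Bull. Lond. Math. Soc. 40 (2008), 439--446.

\bibitem{BdS2}
J.~Borger and B.~de~Smit, \emph{Explicit class field theory and the algebraic
geometry of $\Lambda$-rings}, arXiv:1809.02295.

\bibitem{Bost}
J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields},
Publ. Math. IH\'ES 93 (2001), 161--221.

\bibitem{Brion}
M.~Brion, \emph{Some structure theorems for algebraic groups}, Proc. Sympos.
Pure Math. 94 (2017), 53--126.

\bibitem{CC}
D.~V. Chudnovsky and G.~V. Chudnovsky, \emph{Applications of Pad\'e
approximations to the Grothendieck conjecture on linear differential equations},
Lecture Notes in Math. 1135, Springer, 1985, 52--100.

\bibitem{Clauwens}
F.~J.~B.~J. Clauwens, \emph{Commuting polynomials and $\lambda$-ring structures
on $\bZ[x]$}, J. Pure Appl. Algebra 95 (1994), 261--269.

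\bibitem{CLS}
D.~Cox, J.~Little and H.~Schenck, \emph{Toric varieties}, Amer. Math. Soc.,
2011.

\bibitem{Deligne}
P.~Deligne, \emph{Cristaux ordinaires et coordonn\'ees canoniques}, Lecture
Notes in Math. 868, Springer, 1981, 80--137.

\bibitem{DS}
T.-C.~Dinh and N.~Sibony, \emph{Sur les endomorphismes holomorphes permutables
de $\bP^k$}, Math. Ann. 324 (2002), 33--70.

\bibitem{JXZ}
Z.~Ji, J.~Xie and G.-R.~Zhang, \emph{Cyclotomic integral points for affine
dynamics}, arXiv:2511.13443.

\bibitem{Laurent}
M.~Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. 78
(1984), 299--327.

\bibitem{Machida}
K.~Machida, \emph{Order reduction of $\Lambda$-marked monomial ideals and weak
resolutions}, arXiv:2505.04271.

\bibitem{MS}
V.~B. Mehta and V.~Srinivas, \emph{Varieties in positive characteristic with
trivial tangent bundle}, Compositio Math. 64 (1987), 191--212.

\bibitem{Stacks}
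The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem{Wilkerson}
C.~Wilkerson, \emph{Lambda-rings, binomial domains, and vector bundles over
$\bC P(\infty)$}, Comm. Algebra 10 (1982), 311--328.

\end{thebibliography}

\end{document}
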